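\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ASL}{ASL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fin}{\mathrm{fin}}

\title[The Circle Problem in Progressions]{The Gauss Circle Problem in
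Arithmetic Progressions to Moduli of Small Radical}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $r_2(n)$ count the representations of $n$ as a sum of two squares.
Weil's bound shows that $r_2(n)$, for $n \leq x$, is equidistributed in
progressions to moduli $q \leq x^{2/3-\epsilon}$.
We extend this range to $q \leq x^{7/10-\epsilon}$ for every modulus prime to
$6$ whose radical is a small power of $q$, and in particular for all high powers
of primes $p \geq 5$. The same holds for the divisor function.

Both results follow from the equidistribution of the points of a conic modulo
$q$ in every square of side $q^{5/7+\epsilon}$, where the classical exponent is
$3/4$. The proof rests on a twelfth moment estimate over the adelic space of
affine lattices.
\end{abstract}

\maketitle

\section{Introduction}

The Gauss circle problem asks for the size of the discrepancy
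\begin{equation*}
  P_2(x) := \sum_{0 \leq n \leq x} r_2(n) - \pi x.
\end{equation*}
Sierpi\'nski proved that $P_2(x) \ll x^{1/3}$, and the conjectured exponent is
$\frac14 + \epsilon$.
The method of Bombieri, Iwaniec and Mozzochi~\cite{IM} led to Huxley's exponent
$\frac{131}{416}$~\cite{Huxley} and recently to the exponent
$\frac{209}{670} = 0.3119\ldots$ of Cen, Gao, Zhang and Zhang~\cite{CGZZ}.

Finer questions about $P_2$ lead to arithmetic progressions.
The work of Hulse, Kuan, Lowry-Duda and Walker~\cite{HKLW} on the second moment
of $P_2$ is built on the correlations $r_2(n)r_2(n+h)$.
After one factor is written as $4\sum_{q \mid n} \chi_4(q)$, these become sums
of the form
\begin{equation*}
  S_2(x;q,a) := \sum_{\substack{0 \leq n \leq x \\ n \equiv a \bmod q}} r_2(n).
\end{equation*}
The \emph{circle problem in progressions} asks how large $q$ may be in an
asymptotic formula for $S_2(x;q,a)$.
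Weil's bound for Kloosterman sums allows $q \leq x^{2/3-\epsilon}$; see
Smith~\cite{Smith} and Tolev~\cite{Tolev}.
For the divisor function $\tau(n)$ this range is due to Selberg and
Hooley~\cite{Hooley}.
The progression must then contain $x^{1/3+\epsilon}$ terms, so this is the
counterpart of Sierpi\'nski's bound.

The exponent $\frac23$ has not been improved for general moduli.
For $\tau(n)$ it has been reached or passed on average over
$q$~\cite{FI, GM}, and it has been passed for two kinds of individual moduli.
Irving~\cite{Irving} obtained $\frac23 + \frac1{246}$ for smooth squarefree $q$.
Khan~\cite{Khan} and Liu, Shparlinski and Zhang~\cite{LSZ} obtained
$\frac23 + \delta$, with a small $\delta > 0$, for high prime powers.

Our main result gives the exponent $\frac7{10} = \frac23 + \frac1{30}$.
Write $\rad(q)$ for the product of the primes dividing $q$.

\begin{theorem}\label{thm:circle}
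  For every $\epsilon > 0$ there are $\eta, \delta > 0$ with the following
  property. If $(q,6a) = 1$, $\rad(q) \leq q^\eta$ and
  $q \leq x^{7/10-\epsilon}$, where $x \geq 2$, then
  \begin{equation*}
    S_2(x;q,a) = \frac{\pi x}{q} \prod_{p \mid q}
    \Big(1 - \frac{\chi_4(p)}{p}\Big)
    + O_\epsilon\Big(\frac{x}{q^{1+\delta}}\Big).
  \end{equation*}
\end{theorem}

\begin{theorem}\label{thm:divisor}
  Under the same hypotheses,
  \begin{equation*}
    \sum_{\substack{n \leq x \\ n \equiv a \bmod q}} \tau(n)
    = \frac{1}{\varphi(q)} \sum_{\substack{n \leq x \\ (n,q) = 1}} \tau(n)
    + O_\epsilon\Big(\frac{x \log x}{q^{1+\delta}}\Big).
  \end{equation*}
\end{theorem}

These theorems apply to $q = p^k$ for all $k \geq 1/\eta$, uniformly in
$p \geq 5$, and they involve no average over $q$ or $a$.
The progression may have as few as $x^{3/10+\epsilon}$ terms.
This is fewer than the bounds for $P_2$ quoted above require of an interval.

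Both are consequences of a theorem on conics.
Let $Q$ be an integral binary quadratic form of discriminant $\Delta$, let
$\chi = (\frac{\Delta}{\cdot})$, and put
\begin{equation*}
  \fs(q) := \prod_{p \mid q} \Big(1 - \frac{\chi(p)}{p}\Big).
\end{equation*}
When $(q, 2a\Delta) = 1$, the congruence $Q(v) \equiv a$ has $q\,\fs(q)$
solutions modulo $q$.

\begin{theorem}\label{thm:conic}
  For every $0 < \epsilon \leq 1$ there is $\eta > 0$ with the following
  property. Suppose that $(q, 6a\Delta) = 1$ and $\rad(q) \leq q^\eta$.
  Let $\cB \subset \R^2$ be an axis-parallel box with sides
  $M, N \geq q^\epsilon$ and area $MN \geq q^{10/7+\epsilon}$.
  Assume that $M = N$ or that $Q(v) = v_1v_2$. Then
  \begin{equation*}
    \#\{v \in \cB \cap \Z^2 : Q(v) \equiv a \bmod q\}
    = \frac{MN}{q} \big(\fs(q) + O_\epsilon(q^{-\epsilon/60})\big),
  \end{equation*}
  uniformly in $Q$, in $a$, and in the position of $\cB$.
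\end{theorem}

In particular, the modular hyperbola $v_1v_2 \equiv a \bmod q$ is
equidistributed in all squares of side $q^{5/7+\epsilon}$.
Weil's bound requires side $q^{3/4+\epsilon}$; see the
survey~\cite{Shparlinski}.

The papers~\cite{Irving, Khan, LSZ} apply Poisson summation and then find
cancellation among Kloosterman sums.
In the new range we use no summation formula.
We keep the conic fixed and let the lattice $\Z^2$ vary in the space
$\ASL_2(\A)/\ASL_2(\Q)$, where $\ASL_2$ denotes the group of affine maps of
determinant one.
On a $p$-adically short arc with parameter $\xi$, small affine maps change $Q$
by an arbitrary small combination of $\xi$, $\xi^2$ and $\xi^3$.
A form of the cubic case of Vinogradov's mean value theorem therefore separates
an arc into shorter arcs in $L^{12}$.
As the measure on lattices is invariant, this step can be repeated until a
typical arc holds very few points.

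The outcome is roughly as follows.
For a box of area $X$, the count deviates noticeably from its mean only on a set
of lattices of measure at most $(X/q)^{-6}$.
On the other hand, the count is nearly constant on a neighborhood of $\Z^2$ of
measure $X/q^4$.
The second measure exceeds the first exactly when $X > q^{10/7}$.

Several of the ingredients come from elsewhere.
The mean value estimate in \S\ref{sec:decoupling} is a known $p$-adic form of
theorems of Wooley~\cite{WooleyCubic, WooleyNested} and Bourgain, Demeter and
Guth~\cite{BDG}.
Applying a decoupling inequality repeatedly, each time to a local model, is an
idea of Pramanik and Seeger~\cite{PS}.
The weight in our twelfth moment is modeled on the refined decoupling inequality
of Guth, Iosevich, Ou and Wang~\cite{GIOW}; see~\cite{GGW} for related incidence
estimates for the moment curve.
The comparison of arcs under integral affine maps also underlies~\cite{IM} and
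the work of Swinnerton-Dyer~\cite{SD}, whose exponent $\frac35$ for lattice
points on a convex curve corresponds to our $\frac3{10}$.

\section*{Directions for Further Research}

The expected range in Theorems~\ref{thm:circle} and~\ref{thm:divisor} is
$q \leq x^{1-\epsilon}$ for every $q$.
Our argument needs a long chain of nested arcs, and so it gives nothing for
prime or squarefree moduli.
For the same reason it does not improve the error term for
$\sum r_2(n)r_2(n+h)$, in which typical moduli occur.
We also prove no new bound for $P_2(x)$.

The condition $(q,6) = 1$ is used only to invert $2$ and $3$ in local
computations, and we expect that it can be removed.
Passing $\frac7{10}$ by this method would require a moment beyond the twelfth.

\section{Decomposition of the Congruence}\label{sec:decomposition}

In this section, we expand the congruence in Ramanujan sums.
We estimate the terms of small conductor by the classical method, and we rewrite
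the others in a form suited to the later sections.

Until the end of \S\ref{sec:pointwise} we keep the hypotheses of
Theorem~\ref{thm:conic}.
By symmetry we may suppose that the horizontal side $M$ is at most $N$. Put
\begin{equation*}
  f := Q - a, \quad X := MN, \quad R := \rad(q), \quad
  \kappa := \frac{\epsilon}{30}, \quad K := \lceil 1/\kappa \rceil, \quad
  Y := q^\kappa.
\end{equation*}
Implied constants may depend on $\epsilon$, and $e(z) = e^{2\pi i z}$.
We write $A \lesssim B$ if $|A| \leq CR^C B$ for some $C = C(\epsilon)$.
For example, $\fs(d)^{\pm 1} \lesssim 1$ when $d \mid q$.
We choose $\eta$ last, so that each of the finitely many factors $R^C$ that
arise is at most $q^{\kappa/4}$.
We may assume that $q$ is large in terms of $\epsilon$, as the theorem is
otherwise trivial.

Let $(z_1,z_2)$ be the center of $\cB$, and set
\begin{equation*}
  \iota(v) := \Big(\frac{v_1 - z_1}{M}, \frac{v_2 - z_2}{N}\Big), \qquad
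  \cB_j := \iota^{-1}\big([-j,j]^2\big).
\end{equation*}
Let $w : \R^2 \to [0,1]$ be smooth and supported in $[-1,1]^2$, with derivatives
of order $j$ bounded by $O_j(Y^j)$, and put $W := w \circ \iota$.
For $r \mid q$ we have
\begin{equation}\label{eq:expansion}
  r \sum_{\substack{v \in \Z^2 \\ r \mid f(v)}} W(v) = \sum_{d \mid r} \Phi_d,
  \qquad \Phi_d := \sum_{v \in \Z^2} W(v)\, c_d(f(v)),
\end{equation}
in which $c_d$ is the Ramanujan sum.

\begin{lemma}\label{lem:poisson}
  Let $d \mid q$ and $A \geq 0$. If $d$ is squarefree, then
  \begin{equation*}
    \Phi_d = \frac{\mu(d)\chi(d)}{d} X \int_{\R^2} w + O(X/q).
  \end{equation*}
  Otherwise, $\Phi_d \ll_A Y^2 \tau(d)\, d^{3/2} \min(1, Yd/N)^A$.
\end{lemma}

\begin{proof}
  Apply Poisson summation modulo $d$ and evaluate the Gauss sum attached to $Q$.
  This gives
  \begin{equation*}
    \Phi_d = \frac{\chi(d)}{d} \sum_{h \in \Z^2} \widehat{W}(h/d)
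    \sum_{\substack{t \bmod d \\ (t,d) = 1}}
    e\Big(\!-\frac{at + Q^*(h)\overline{t}}{d}\Big),
  \end{equation*}
  where $Q^*$ is a quadratic form modulo $d$, equal to $h_1h_2$ when
  $Q = v_1v_2$.
  Since $(a,d) = 1$, the inner sum is at most $\tau(d)d^{1/2}$ in absolute
  value~\cite[Corollary~11.12]{IK}, and it equals $\mu(d)$ when $Q^*(h) = 0$.
  With $H_1 = Yd/M$ and $H_2 = Yd/N$, integration by parts gives
  \begin{equation*}
    \widehat{W}(h/d) \ll_A X \big(1 + |h_1|/H_1 + |h_2|/H_2\big)^{-A}.
  \end{equation*}

  If $d$ is squarefree then $d \leq R$, so $H_2 \leq H_1 \leq q^{-\kappa}$ and
  the terms with $h \neq 0$ are negligible.
  If $d$ is not squarefree, then the term $h = 0$ vanishes.
  When $Q = v_1v_2$, so does every term with $h_1h_2 = 0$.
  In both cases of Theorem~\ref{thm:conic}, the sum of $|\widehat{W}(h/d)|$ over
  the remaining $h$ is $O_A(XH_1H_2 \min(1,H_2)^A)$, and $XH_1H_2 = Y^2d^2$.
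\end{proof}

For larger $d$ we use sums of the form
\begin{equation}\label{eq:Psi}
  \Psi := \sum_{\substack{v \in \Z^2 \\ \ell \mid f(v)}} W(v)\psi(v), \qquad
  \psi(v) := e\Big(\frac{t f(v)}{\ell \varpi^3}\Big),
\end{equation}
where $\ell$, $\varpi$ and $t$ are positive integers satisfying
\begin{equation}\label{eq:conditions}
  \varpi^{2K+3} \mid \ell, \qquad \ell\varpi^3 \mid q, \qquad (t,\varpi) = 1.
\end{equation}

\begin{lemma}\label{lem:reduction}
  Let $d \mid q$, and let $\varpi$ be the largest integer with
  $\varpi^{2K+6} \mid d$.
  Then $d \lesssim \varpi^{2K+6}$, and there are $\ell$ and $t$
  satisfying~\eqref{eq:conditions} such that $\ell\varpi^3 \mid d$ and
  $\Phi_d \lesssim d\,|\Psi|$.
\end{lemma}

\begin{proof}
  The quotient $d/\varpi^{2K+6}$ divides $R^{2K+5}$, which proves the first
  claim.
  Write $d = d_0d_1$, where $d_0$ is the largest divisor of $d$ prime to
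  $\varpi$, so that $d_0 \lesssim 1$. Then $c_d = c_{d_0}c_{d_1}$, and
  \begin{equation*}
    c_{d_0}(u) = \sum_{g \mid d_0} \mu\Big(\frac{d_0}{g}\Big) g\,
    \mathbf{1}_{g \mid u}, \qquad
    c_{d_1}(u) = \frac{d_1}{\varpi^3} \mathbf{1}_{d_1\varpi^{-3} \mid u}
    \sum_{\substack{1 \leq t' \leq \varpi^3 \\ (t',\varpi) = 1}}
    e\Big(\frac{t'u}{d_1}\Big).
  \end{equation*}
  Hence $\Phi_d$ is a linear combination of sums~\eqref{eq:Psi} with
  $\ell = gd_1/\varpi^3$ and $t = gt'$.
  The absolute values of the coefficients add up to at most
  $d_0^2d_1 \lesssim d$.
\end{proof}

\section{A Mean Value Estimate for the Twisted Cubic}\label{sec:decoupling}

In this section, we record the decoupling inequality that we need.
It is known in substance~\cite{WooleyNested, JL}.
We include a proof because the dependence on $p$ matters to us.
The argument adapts those of Heath-Brown~\cite{HB} and of Guo, Li, Yung and
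Zorin-Kranich~\cite{GLYZ}. Apart from $\kappa$, the notation of this section is
independent of the rest of the paper.

Let $p \geq 5$ be prime, let $k \in \{2,3\}$, and put $P = k(k+1)$.
Let $e_p$ be the standard character of $\Q_p$, with kernel $\Z_p$.
A \emph{model curve} is a tuple $\phi \in \Z_p[\xi]^k$ with
$\phi_i \equiv \xi^i \bmod p$ coefficientwise.
A \emph{class of depth $j$} is a coset of $p^j\Z_p$ in $\Z_p$.
Given a finitely supported $A : \Z_p \to \mathbb{C}$ and a class $I$, set
\begin{equation*}
  F_I(c) := \sum_{\xi \in I} A(\xi)\, e_p(c \cdot \phi(\xi)), \qquad
  F := F_{\Z_p}.
\end{equation*}
Fix $s \geq 0$.
Integrals and norms are taken with respect to the Haar probability measure on a
compact subgroup $H$ of $\Q_p^k$ that contains $p^{-ks}\Z_p^k$.
For $I$ of depth at most $s$, write
\begin{equation*}
  [I]^2 := \sum_{I' \subset I \text{ of depth } s} \|F_{I'}\|_P^2.
\end{equation*}
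Let $D(s) = D_k(s)$ be the least constant such that
$\|F\|_P \leq D(s)\,[\Z_p]$ for all $\phi$, $A$ and $H$.
Trivially $D(s) \leq p^{s/2}$.

\begin{proposition}\label{prop:decoupling}
  We have $D_k(s) \leq p^{C + \kappa s}$, where $C$ depends only on $\kappa$.
\end{proposition}

We first normalize the curve near a point $\rho \in \Z_p$.
The matrix of Taylor coefficients of $\phi$ at $\rho$ of orders $1, \ldots, k$
is unipotent modulo $p$, and the higher coefficients are divisible by $p$.
So there is $T \in \GL_k(\Z_p)$ for which
$\phi^\rho(u) := T(\phi(\rho+u) - \phi(\rho))$ satisfies
\begin{equation}\label{eq:normal}
  \phi_i^\rho(u) \in u^i + p\,u^{k+1}\Z_p[u].
\end{equation}
For $0 \leq j \leq s$, the polynomials $p^{-ij}\phi_i^\rho(p^j\xi)$ again form a
model curve.
The corresponding linear change of the variable $c$ carries $H$ to a group
containing $p^{-k(s-j)}\Z_p^k$.
This rescaling shows that
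\begin{equation}\label{eq:rescale}
  \|F_I\|_P \leq D(s-j)\,[I] \qquad \text{for $I$ of depth $j \leq s$.}
\end{equation}

For $1 \leq b \leq s$, let $B_s(b)$ be the least constant such that
\begin{equation*}
  \int |F_I|^2 |F_J|^{P-2} \leq B_s(b)^P\, [I]^2 [J]^{P-2}
\end{equation*}
for all $\phi$, $A$ and $H$, whenever $J$ has depth $b$, the depth of $I$ lies
in $[1,b]$, and $I$ and $J$ are incongruent modulo $p$.

\begin{lemma}\label{lem:bilinear}
  If $kb \leq s$, then
  \begin{equation*}
    B_s(b) \leq E(b)\, B_s(kb)^{1/k} D(s-b)^{1-1/k},
  \end{equation*}
  where $E(b) = 1$ for $k = 2$ and $E(b) = D_2(2b)^{1/6}$ for $k = 3$.
\end{lemma}

\begin{proof}
  Choose $\rho \in J$.
  Translate $c$ within $H$ so as to add $y\,\phi_k^\rho(\xi - \rho)$, and a
  constant, to the phase. Here $y \in p^{-kb}\Z_p$ is arbitrary.
  By~\eqref{eq:normal} this leaves $|F_J|$ unchanged.
  On $I$ the derivative of $\phi_k^\rho(\xi-\rho)$ is a unit, so this polynomial
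  preserves $p$-adic distances there.
  Averaging over $y$ gives
  \begin{equation}\label{eq:orthogonal}
    \int |F_I|^2|F_J|^{P-2}
    = \sum_{I' \subset I \text{ of depth } kb} \int |F_{I'}|^2|F_J|^{P-2}.
  \end{equation}
  By H\"older's inequality and~\eqref{eq:rescale}, each summand is at most
  \begin{equation*}
    \Big(\int |F_{I'}|^{2k}|F_J|^{P-2k}\Big)^{1/k}
    \big(D(s-b)[J]\big)^{P(1-1/k)}.
  \end{equation*}
  Since $\sum [I']^2 = [I]^2$, it suffices to show that
  \begin{equation}\label{eq:swap}
    \int |F_{I'}|^{2k}|F_J|^{P-2k}
    \leq E(b)^{kP} B_s(kb)^P\, [I']^{2k}[J]^{P-2k}.
  \end{equation}
  For $k = 2$ this is the definition of $B_s(2b)$.

  Let $k = 3$ and choose $\rho' \in I'$.
  Add $y_2\phi_2^{\rho'}(\xi-\rho') + y_3\phi_3^{\rho'}(\xi-\rho')$ to the
  phase, where $y_2, y_3 \in p^{-6b}\Z_p$.
  This leaves $|F_{I'}|$ unchanged.
  On $J$, write $\xi - \rho' = u_0 + p^b\zeta$ with $u_0$ a fixed unit.
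  The Taylor coefficients of orders $1$ and $2$ of
  $(\phi_2^{\rho'}, \phi_3^{\rho'})$ at $u_0$ have determinant congruent to
  $3u_0^2$ modulo $p$.
  Up to constants and the action of $\GL_2(\Z_p)$, this pair therefore equals
  $(p^b\tilde\phi_1(\zeta), p^{2b}\tilde\phi_2(\zeta))$ for a model curve
  $\tilde\phi$ with two components.
  The coefficients of $\tilde\phi$ in the phase run over a group containing
  $p^{-4b}\Z_p^2$.
  Apply the definition of $D_2(2b)$ to the average over $(y_2,y_3)$, and then
  Minkowski's inequality in $c$. This gives
  \begin{equation*}
    \int |F_{I'}|^6|F_J|^6 \leq D_2(2b)^6
    \bigg(\sum_{J' \subset J \text{ of depth } 3b}
    \Big(\int |F_{I'}|^6|F_{J'}|^6\Big)^{1/3}\bigg)^3.
  \end{equation*}
  The last integrand is the geometric mean of $|F_{I'}|^2|F_{J'}|^{10}$ and
  $|F_{I'}|^{10}|F_{J'}|^2$, so its integral is at most
  $B_s(3b)^{12}[I']^6[J']^6$. This proves~\eqref{eq:swap}.
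\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decoupling}]
  We have
  \begin{equation*}
    |F|^2 = \sum_{I \text{ of depth } s} |F_I|^2
    + \sum_{j=0}^{s-1} \sum_{I \text{ of depth } j} \sum_{I_1 \neq I_2}
    F_{I_1}\overline{F_{I_2}},
  \end{equation*}
  where $I_1, I_2 \subset I$ have depth $j+1$.
  Rescaling $I$ and applying the Cauchy--Schwarz inequality gives
  $\|F_{I_1}F_{I_2}\|_{P/2} \leq B_{s-j}(1)^2[I_1][I_2]$.
  Taking $L^{P/2}$ norms, we find that
  \begin{equation}\label{eq:whitney}
    D(s)^2 \leq 1 + p \sum_{n=1}^{s} B_n(1)^2.
  \end{equation}

  We treat $k = 2$ first and then $k = 3$.
  In either case we may thus assume that $E(b) \leq p^{C_0 + \kappa b/3}$ if
  $k = 3$, with $C_0 = C_0(\kappa) \geq 0$, and we put $C_0 = 0$ if $k = 2$.
  Suppose inductively that $D(n) \leq p^{C+\kappa n}$ for $n < s$.
  For $kb \leq n \leq s$, Lemma~\ref{lem:bilinear} gives
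  \begin{equation*}
    \frac{B_n(b)}{p^{C+\kappa n}}
    \leq p^{C_0 - \kappa b/3} \Big(\frac{B_n(kb)}{p^{C+\kappa n}}\Big)^{1/k}.
  \end{equation*}
  Also $B_n(b) \leq p^{C+\kappa n}$ for all $1 \leq b \leq n$, by H\"older's
  inequality and~\eqref{eq:rescale}.
  Iterating with $b = 1, k, \ldots, k^{r-1}$ yields
  \begin{equation*}
    B_n(1) \leq p^{2C_0 - \kappa r/3}\, p^{C+\kappa n}
    \qquad (k^r \leq n \leq s).
  \end{equation*}
  Choose $r$, depending only on $\kappa$, so large that these $n$ contribute at
  most $\frac12 p^{2C+2\kappa s}$ to~\eqref{eq:whitney}.
  Since $B_n(1) \leq p^{n/2}$, the other terms contribute at most
  $1 + k^rp^{k^r+1}$.
  This is at most $\frac12 p^{2C}$ once $C$ is large in terms of $\kappa$, which
  closes the induction.
\end{proof}

\section{Arcs Containing Many Points}\label{sec:arcs}

In this section, we divide the conic into arcs and show that the unusually rich
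arcs hold few points in total.

Fix $\ell$, $\varpi$ and $t$ as in~\eqref{eq:conditions}, and put
\begin{equation*}
  m := \varpi^K, \qquad \cT := \{v \in \Zh^2 : \ell \mid f(v)\}.
\end{equation*}
For $r \mid m$, an \emph{arc of level $r$} is a nonempty intersection of $\cT$
with a coset of $r\Zh^2$.
By Hensel's lemma, these arcs correspond to the $r\,\fs(r)$ solutions of
$f \equiv 0 \bmod r$.
The letter $\omega$ always denotes an arc of level $m$.
Let $Z$ be a number satisfying
\begin{equation}\label{eq:Z}
  Z \geq C_1\Big(1 + \frac{X}{m^3} + \frac{N}{m^2}\Big),
\end{equation}
where $C_1$ is a large absolute constant.
Put $n_\omega := \#(\omega \cap \Z^2 \cap \cB_2)$, and call $\omega$
\emph{heavy} if $n_\omega > Z$.

\begin{lemma}\label{lem:heavy}
  We have
  \begin{equation*}
    \sum_{\omega \text{ heavy}} n_\omega \lesssim \frac{X}{m^2Z}.
  \end{equation*}
\end{lemma}

\begin{proof}
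  Let $\beta(v,u) = Q(v+u) - Q(v) - Q(u)$, and let
  $\|u\| = \max(|u_1|/M, |u_2|/N)$.
  Suppose that $v$ and $v + mu$ are integer points of $\omega$.
  Since $m^2 \mid \ell$ and
  \begin{equation*}
    f(v+mu) - f(v) = m\beta(v,u) + m^2Q(u),
  \end{equation*}
  the vector $u$ lies in $\cL_\omega := \{u \in \Z^2 : m \mid \beta(v,u)\}$.
  This lattice depends only on $\omega$. It has index $m$, because
  $\beta(v,v) \equiv 2a \bmod m$.
  Let $u_\omega$ be a nonzero vector of $\cL_\omega$ of least norm.
  The usual bound for the number of points of a planar lattice in a ball gives
  \begin{equation*}
    n_\omega \ll 1 + \frac{1}{m\|u_\omega\|} + \frac{X}{m^3}.
  \end{equation*}
  By~\eqref{eq:Z}, a heavy arc therefore satisfies
  \begin{equation}\label{eq:short}
    n_\omega \ll \frac{1}{m\|u_\omega\|}, \qquad
    \|u_\omega\| \leq \rho, \quad \text{where } \rho \asymp \frac{1}{mZ}.
  \end{equation}

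  If $Q = v_1v_2$, then a nonzero vector of $\cL_\omega$ on a coordinate axis is
  divisible by $m$, and so has norm at least $m/N > \rho$.
  Let $\mathcal{V}$ consist of all nonzero integer vectors if $M = N$, and of
  those with $u_1u_2 \neq 0$ otherwise.
  Then $u_\omega \in \mathcal{V}$ for every heavy arc.
  For each $y > 0$, the set $\mathcal{V}$ has $O(Xy^2)$ elements of norm at most
  $y$, and the sum of $\|u\|^{-1}$ over these elements is $O(Xy)$.

  Now fix $u \in \mathcal{V}$ and let $g = (u_1,u_2,m)$.
  If $u \in \cL_\omega$, then the points $v$ of $\omega$ satisfy
  $\beta(v,u/g) \equiv 0 \bmod m/g$.
  Modulo each prime power dividing $m/g$, this makes $v$ a multiple of a fixed
  primitive vector, and $Q(v) \equiv a$ leaves at most two multiples.
  Each solution of $f \equiv 0$ modulo $m/g$ has $\lesssim g$ lifts modulo $m$.
  Hence $u$ lies in $\cL_\omega$ for $\lesssim g$ arcs $\omega$.
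  Writing $u = gu'$, we conclude from~\eqref{eq:short} that
  \begin{equation*}
    \sum_{\omega \text{ heavy}} n_\omega
    \lesssim \frac1m \sum_{g \mid m}
    \sum_{\substack{u' \in \mathcal{V} \\ \|u'\| \leq \rho/g}} \frac{1}{\|u'\|}
    \ll \frac{X\rho}{m} \sum_{g \mid m} \frac1g
    \lesssim \frac{X}{m^2Z}. \qedhere
  \end{equation*}
\end{proof}

\section{Twelfth Moment Analysis}\label{sec:moment}

In this section, we extend $\Psi$ to a function on the space of affine lattices
and estimate a weighted twelfth moment of that function.

Let $\A$ be the ring of adeles of $\Q$, and write its elements as
$v = (v_\infty, v_\fin)$.
The quotient $\cX = \ASL_2(\A)/\ASL_2(\Q)$ is the space of affine lattices
$\Lambda = g\Q^2 \subset \A^2$.
It has an $\ASL_2(\A)$-invariant probability measure $\nu$, since
$\SL_2(\A)/\SL_2(\Q)$ has finite volume and $\A/\Q$ is compact.
This measure comes from the product of a fixed Haar measure on $\ASL_2(\R)$ and
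the Haar measure at the finite places that gives $\ASL_2(\Zh)$ mass one.
Averaging over translations shows that, for Borel sets $E \subset \A^2$,
\begin{equation}\label{eq:siegel}
  \int_{\cX} \#(\Lambda \cap E)\, d\nu(\Lambda) = \Vol(E),
\end{equation}
where $[0,1)^2 \times \Zh^2$ has volume one.

The function $\psi$ in~\eqref{eq:Psi} is periodic, so it extends to $\Zh^2$.
For an arc $\omega$ of level $m$, define
\begin{align*}
  \cN_\omega(\Lambda) &:= \#\big(\Lambda \cap (\cB_1 \times \omega)\big), \\
  \Psi_\omega(\Lambda) &:= \mathbf{1}_{\cN_\omega(\Lambda) \leq Z}
  \sum_{v \in \Lambda \cap (\cB_1 \times \omega)} W(v_\infty)\psi(v_\fin).
\end{align*}
If $I$ is any arc, including $\cT$, let $\cN_I$ and $\Psi_I$ be the sums of
these functions over $\omega \subset I$. Note that $|\Psi_I| \leq \cN_I$. We set
\begin{equation*}
  \cE_I := \int_{\cX} \frac{|\Psi_I|^{12}}{\cN_I^{\,5}}\, d\nu,
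\end{equation*}
with the convention that $0/0 = 0$.

\begin{proposition}\label{prop:moment}
  We have $\cE_{\cT} \lesssim \varpi^{22}m^{12\kappa}Z^6X/\ell$.
\end{proposition}

The proof raises the level one prime at a time.
In the next two lemmas, $p^s$ exactly divides $\varpi$, with $s \geq 1$, and $I$
is an arc of level $r$, where $\varpi^2 \mid r$ and $rp^s \mid m$.
We regard $\ASL_2(\Q_p)$ as a subgroup of $\ASL_2(\A)$.

\begin{lemma}\label{lem:local}
  There are a function $\xi : I \to \Z_p$, units
  $\lambda_1, \lambda_2, \lambda_3 \in \Z_p^\times$, and a continuous family
  $g_\alpha \in \ASL_2(\Q_p)$, $\alpha \in \Z_p^3$, with the following
  properties.
  \begin{enumerate}
    \item Two points of $I$ lie in the same arc of level $rp^s$ if and only if
      their values of $\xi$ are congruent modulo $p^s$.
    \item Each $g_\alpha$ maps every arc $\omega \subset I$ of level $m$ onto
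      itself.
    \item For $v \in I$ and $\xi = \xi(v)$, we have
      \begin{equation*}
        \psi(g_\alpha v) = \psi(v)\, e_p\Big(
        \frac{\lambda_1\alpha_1\xi + \lambda_2\alpha_2\xi^2
        + \lambda_3\alpha_3\xi^3}{p^{3s}}\Big).
      \end{equation*}
  \end{enumerate}
\end{lemma}

\begin{proof}
  Every arc is the product of its local components, so we work in $\Q_p^2$.
  Let $p^j$ and $p^n$ be the exact powers of $p$ dividing $r$ and $\ell$, and
  put $\theta = p^{n-2j}$.
  We have $2s \leq j \leq (K-1)s$ and $n \geq (2K+3)s$. Hence
  \begin{equation}\label{eq:depths}
    p^{3s} \mid \theta, \qquad p^{3s} \mid p^{2j}, \qquad
    p^{Ks} \mid p^j\theta.
  \end{equation}

  By Hensel's lemma, the component $I_p$ contains a point $v_0$ with
  $Q(v_0) = a$.
  Complete it to a basis $v_0, u$ of $\Z_p^2$ that is orthogonal for $Q$.
  Then $b := Q(u)$ is a unit, as $p \nmid 2\Delta$.
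  Introduce affine coordinates $(\xi,\zeta)$ by
  \begin{equation*}
    v = (1 + p^{2j}\zeta)v_0 + p^j\xi u.
  \end{equation*}
  In these coordinates,
  \begin{equation*}
    f(v) = p^{2j}\tilde f(\xi,\zeta), \qquad
    \tilde f(\xi,\zeta) := 2a\zeta + b\xi^2 + ap^{2j}\zeta^2.
  \end{equation*}
  If $v \in I_p$, then $\xi \in \Z_p$ and $p^{2j}\zeta \in p^j\Z_p$.
  Thus $2 + p^{2j}\zeta$ is a unit, and $\tilde f \in \Z_p$ forces
  $\zeta \in \Z_p$. It follows that
  \begin{equation*}
    I_p = \{(\xi,\zeta) \in \Z_p^2 : \theta \mid \tilde f(\xi,\zeta)\}.
  \end{equation*}
  Since $2j \geq j+s$, this gives (1).

  Let $g_\alpha$ act on the column $(\xi,\zeta)$ by the matrix
  \begin{equation*}
    \begin{pmatrix} 1 & 0 \\ \theta\alpha_1 & 1 \end{pmatrix}
    \begin{pmatrix} 1+\theta\alpha_2 & 0 \\
      0 & (1+\theta\alpha_2)^{-1} \end{pmatrix}
    \begin{pmatrix} 1 & \theta\alpha_3 \\ 0 & 1 \end{pmatrix}.
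  \end{equation*}
  This is an affine map of determinant one in the variable $v$.
  The matrix and its inverse are congruent to the identity modulo $\theta$.
  Both therefore preserve $I_p$ and move each $v \in I_p$ by an element of
  $p^j\theta\Z_p^2$. By~\eqref{eq:depths}, this gives (2).

  Modulo $\theta^2$, the map $g_\alpha$ adds
  $\theta(\alpha_2\xi + \alpha_3\zeta,\ \alpha_1\xi - \alpha_2\zeta)$ to
  $(\xi,\zeta) \in I_p$.
  By~\eqref{eq:depths} we have $2a\zeta \equiv -b\xi^2 \bmod p^{3s}$ on $I_p$.
  So, modulo $\theta p^{3s}$,
  \begin{align*}
    \tilde f \circ g_\alpha - \tilde f
    &\equiv \theta\big(2a(\alpha_1\xi - \alpha_2\zeta)
      + 2b\xi(\alpha_2\xi + \alpha_3\zeta)\big) \\
    &\equiv \theta\big(2a\alpha_1\xi + 3b\alpha_2\xi^2
      - a^{-1}b^2\alpha_3\xi^3\big).
  \end{align*}
  The coefficients $2a$, $3b$ and $-a^{-1}b^2$ are units, since $p \geq 5$.
  By the Chinese remainder theorem, the factor of $\psi$ at $p$ is
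  $e_p(t_pf(v)/p^{n+3s})$ for some unit $t_p$. This gives (3).
\end{proof}

\begin{lemma}\label{lem:step}
  We have $\cE_I \leq D_3(s)^{12} \sum_{I'} \cE_{I'}$, where $I'$ runs over the
  arcs of level $rp^s$ contained in $I$.
\end{lemma}

\begin{proof}
  Fix $\Lambda$.
  By Lemma~\ref{lem:local}(2), we have
  $\cN_\omega(g_\alpha\Lambda) = \cN_\omega(\Lambda)$ for all
  $\omega \subset I$.
  Thus $\cN_I$, the $\cN_{I'}$, and the cutoffs in the $\Psi_\omega$ are the
  same at $g_\alpha\Lambda$ as at $\Lambda$.
  By parts (1) and (3) of that lemma, the functions
  $\alpha \mapsto \Psi_{I'}(g_\alpha\Lambda)$ are then exponential sums as in
  \S\ref{sec:decoupling}, over distinct classes of depth $s$, with
  $\phi = (\xi,\xi^2,\xi^3)$ and $c_i = \lambda_i\alpha_i/p^{3s}$.
  Let $y_{I'}$ denote their norms in $L^{12}(\Z_p^3)$.
  The definition of $D_3(s)$ and H\"older's inequality give
  \begin{equation*}
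    \int_{\Z_p^3} |\Psi_I(g_\alpha\Lambda)|^{12}\, d\alpha
    \leq D_3(s)^{12} \Big(\sum_{I'} y_{I'}^2\Big)^6
    \leq D_3(s)^{12} \Big(\sum_{I'} \cN_{I'}\Big)^5
    \sum_{I'} \frac{y_{I'}^{12}}{\cN_{I'}^{\,5}}.
  \end{equation*}
  Divide by $\cN_I^{\,5} = (\sum \cN_{I'})^5$ and integrate over $\Lambda$.
  The lemma follows because each $g_\alpha$ preserves $\nu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moment}]
  There are $\lesssim \varpi^2$ arcs $I$ of level $\varpi^2$, and each has
  $\cN_I \leq \cN_{\cT}$. Hence
  $\cE_{\cT} \lesssim \varpi^{22}\sum_I \cE_I$.
  We pass from level $\varpi^2$ to level $m$ by applying Lemma~\ref{lem:step}
  exactly $K-2$ times for each prime dividing $\varpi$.
  By Proposition~\ref{prop:decoupling}, the total loss is at most
  $(R^C\varpi^\kappa)^{12K} \lesssim m^{12\kappa}$.

  At the last level we have $|\Psi_\omega| \leq \min(\cN_\omega, Z)$, so that
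  $|\Psi_\omega|^{12}\cN_\omega^{-5} \leq Z^6\cN_\omega$.
  By~\eqref{eq:siegel},
  \begin{equation*}
    \sum_\omega \cE_\omega \leq Z^6 \Vol(\cB_1 \times \cT)
    = \frac{4Z^6X\,\fs(\ell)}{\ell}. \qedhere
  \end{equation*}
\end{proof}

\begin{remark}
  In the critical range most arcs of level $m$ contain no point of the lattice.
  The weight $\cN_I^{-5}$ ensures that H\"older's inequality costs a power of
  the number of points, and not of the much larger number of arcs.
\end{remark}

\section{Pointwise Analysis of $\Psi$}\label{sec:pointwise}

In this section, we recover a bound for $\Psi$ from its twelfth moment, and we
prove Theorem~\ref{thm:conic}.

Let $U \geq 1$ be the least number such that, for every $r \mid q$, every closed
$M \times N$ box contains at most $UX/r$ integer solutions of
$f \equiv 0 \bmod r$.
This number is finite, and we will bound it at the end of the argument.
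Let $\sigma$ satisfy
\begin{equation}\label{eq:sigma}
  0 < \sigma \leq c_1 \min(1, \ell/N),
\end{equation}
where $c_1$ is a small absolute constant, and put $L := \ell\varpi^3$.

Let $\Omega_\infty$ consist of those $g \in \ASL_2(\R)$ for which each
coefficient of $\iota g \iota^{-1}$ is within $\sigma$ of the corresponding
coefficient of the identity.
Let $\Omega_\fin$ be the subgroup of $\ASL_2(\Zh)$ consisting of the maps
$v \mapsto Av + h$ with $Q \circ A \equiv Q$ and $h \equiv 0$ modulo $L$.
Put $\Omega = \Omega_\infty \times \Omega_\fin$.

\begin{lemma}\label{lem:cell}
  The image $\overline\Omega$ of $\Omega$ in $\cX$ satisfies
  $\sigma^5X/L^4 \lesssim \nu(\overline\Omega)$.
\end{lemma}

\begin{proof}
  We first show that $\Omega$ injects into $\cX$.
  Suppose that $g, g' \in \Omega$ and that $\gamma = g^{-1}g'$ is rational.
  Then $\gamma \in \Omega_\fin$, so $\gamma v = Av + h$ with $A \in \SL_2(\Z)$
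  and $h \in L\Z^2$.
  At the real place, $\iota\gamma\iota^{-1}$ is within $O(\sigma)$ of the
  identity. As $M \leq N$, this forces
  \begin{equation*}
    A = \begin{pmatrix} 1 & 0 \\ c & 1 \end{pmatrix}, \qquad c \ll \sigma N/M.
  \end{equation*}
  If $M = N$, then $c = 0$.
  If $Q = v_1v_2$, then $Q \circ A = Q + cv_1^2$, so $L \mid c$, and $c = 0$
  by~\eqref{eq:sigma}.
  Thus $\gamma$ is a translation with $|h| \ll \sigma N$, and~\eqref{eq:sigma}
  gives $h = 0$.

  The group $\ASL_2(\R)$ has dimension five, and conjugation by $\iota^{-1}$
  multiplies its Haar measure by $X$.
  So $\Omega_\infty$ has measure $\asymp \sigma^5X$.

  For each solution $v$ of $Q(v) \equiv a \bmod L$, there is a vector $u$ modulo
  $L$ that is orthogonal to $v$ and has $\det(v,u) = 1$.
  In the basis $v, u$, the form $Q$ is diagonal with coefficients $a$ and
  $-\Delta/(4a)$, whatever the choice of $v$.
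  Hence the stabilizer of $Q$ in $\SL_2(\Z/L\Z)$ is transitive on the
  $L\,\fs(L)$ solutions.
  Since $\ASL_2(\Z/L\Z)$ has at most $L^5$ elements, $\Omega_\fin$ has measure
  at least $\fs(L)/L^4$.
\end{proof}

\begin{proposition}\label{prop:pointwise}
  Assume~\eqref{eq:conditions}, \eqref{eq:Z} and~\eqref{eq:sigma}. Then
  \begin{equation*}
    \frac{\ell}{X}\, |\Psi| \lesssim \sigma YU + \frac{\ell}{m^2Z}
    + U\varpi^3m^\kappa \Big(\frac{Z}{\sigma}\Big)^{1/2}
    \Big(\frac{\ell^{10}}{X^7}\Big)^{1/12}.
  \end{equation*}
\end{proposition}

\begin{proof}
  Let $\Lambda = g\Q^2$ with $g \in \Omega$.
  The map $g_\fin$ preserves $\cT$ and $\psi$, and it permutes the arcs
  $\omega$.
  The points of $\Lambda \cap (\cB_1 \times \cT)$ are thus the points $gv$ with
  $v \in \Z^2 \cap \cT$ and $g_\infty v \in \cB_1$.
  Every such $v$ lies in $\cB_2$, which contains $O(UX/\ell)$ points of
  $\Z^2 \cap \cT$. In particular,
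  \begin{equation}\label{eq:Nbound}
    \cN_{\cT}(\Lambda) \ll UX/\ell.
  \end{equation}
  On $\cB_2$ we have $W(g_\infty v) - W(v) \ll \sigma Y$.
  Moreover, the cutoff in $\Psi_\omega(\Lambda)$ discards a point $gv$ only if
  $v$ lies on a heavy arc. By Lemma~\ref{lem:heavy},
  \begin{equation}\label{eq:compare}
    \Psi - \Psi_{\cT}(\Lambda) \lesssim \frac{\sigma YUX}{\ell}
    + \frac{X}{m^2Z}.
  \end{equation}

  By Proposition~\ref{prop:moment}, Lemma~\ref{lem:cell} and~\eqref{eq:Nbound},
  some $\Lambda \in \overline\Omega$ satisfies
  \begin{align*}
    |\Psi_{\cT}(\Lambda)|^{12}
    &\lesssim \Big(\frac{UX}{\ell}\Big)^5 \cdot
    \frac{\varpi^{22}m^{12\kappa}Z^6X}{\ell} \cdot
    \frac{\ell^4\varpi^{12}}{\sigma^5X} \\
    &= \Big(\frac{X}{\ell}\Big)^{12}
    \frac{U^5\varpi^{34}m^{12\kappa}Z^6}{\sigma^5} \cdot \frac{\ell^{10}}{X^7}.
  \end{align*}
  Take twelfth roots and apply~\eqref{eq:compare}.
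\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conic}]
  We claim that every $d \mid q$ that is not squarefree satisfies
  \begin{equation}\label{eq:goal}
    \Phi_d \ll UXq^{-2\kappa}.
  \end{equation}
  Lemma~\ref{lem:poisson} proves this if $d^{3/2} \leq Xq^{-5\kappa}$, and also
  if $N \geq dq^{2\kappa}$. We may therefore assume that
  \begin{equation}\label{eq:range}
    X < d^{3/2}q^{5\kappa}, \qquad N < dq^{2\kappa}.
  \end{equation}

  Take $\varpi$, $\ell$ and $t$ from Lemma~\ref{lem:reduction}. Then
  \begin{equation*}
    \varpi \leq q^{\kappa/2}, \qquad m \leq q^{1/2}, \qquad
    m^2\varpi^6 \leq \ell\varpi^3 \leq d \lesssim m^2\varpi^6.
  \end{equation*}
  Together with~\eqref{eq:range}, these give
  \begin{equation*}
    X/m^3 \lesssim q^{19\kappa/2}, \qquad N/m^2 \lesssim q^{5\kappa}, \qquad
    N/\ell \lesssim q^{7\kappa/2}.
  \end{equation*}
  So $Z = q^{10\kappa}$ and $\sigma = q^{-6\kappa}$ satisfy~\eqref{eq:Z}
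  and~\eqref{eq:sigma}.
  Both $d/\ell$ and $\ell/m^2$ are $\lesssim \varpi^3 \leq q^{3\kappa/2}$.
  The hypothesis $X \geq q^{10/7+\epsilon}$ gives
  $(\ell^{10}/X^7)^{1/12} \leq q^{-7\epsilon/12} = q^{-35\kappa/2}$.
  Lemma~\ref{lem:reduction} and Proposition~\ref{prop:pointwise} now show that
  \begin{equation*}
    \frac{\Phi_d}{X} \lesssim Uq^{3\kappa/2}
    \big(q^{-5\kappa} + q^{-17\kappa/2} + q^{10\kappa - 35\kappa/2}\big)
    \ll Uq^{-7\kappa/2}.
  \end{equation*}
  This proves~\eqref{eq:goal}.

  Insert~\eqref{eq:goal} and the squarefree case of Lemma~\ref{lem:poisson}
  into~\eqref{eq:expansion}.
  As $\tau(q) \ll q^\kappa$, we obtain
  \begin{equation}\label{eq:smooth}
    \frac{r}{X} \sum_{r \mid f(v)} W(v)
    = \fs(r) \int_{\R^2} w + O(Uq^{-\kappa})
  \end{equation}
  for every $r \mid q$ and every position of the box.
  We may take $w$ to be a majorant or a minorant of the indicator function of
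  $\iota(\cB)$, with $\int w = 1 + O(1/Y)$.
  The majorant gives $U \ll R + Uq^{-\kappa}$, and hence $U \ll R$.
  Using both choices in~\eqref{eq:smooth} with $r = q$ then proves the theorem,
  since $Rq^{-\kappa} \leq q^{-\epsilon/60}$.
\end{proof}

\section{Estimates for $r_2(n)$ and $\tau(n)$ in Progressions}

In this section, we deduce Theorems~\ref{thm:circle} and~\ref{thm:divisor}.
We may assume that $\epsilon \leq \frac1{10}$.
The condition $q \leq x^{7/10-\epsilon}$ then implies that
$x \geq q^{10/7+2\epsilon}$.
We take $\eta$ from Theorem~\ref{thm:conic} and put $\delta = \epsilon/60$.

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
  Let $Q = v_1^2 + v_2^2$, so that $\chi = \chi_4$ on odd integers.
  Tile the plane by half-open squares of side $x^{1/2}q^{-\epsilon/2}$.
  Theorem~\ref{thm:conic} applies to each of them.
  The squares contained in the disc $Q(v) \leq x$ have total area
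  $\pi x(1 + O(q^{-\epsilon/2}))$, and so do the squares that meet it.
  Summing over these two families gives matching lower and upper bounds for
  $S_2(x;q,a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divisor}]
  We must count the pairs of positive integers with $v_1v_2 \leq x$ and
  $v_1v_2 \equiv a \bmod q$.
  It suffices to show that their number is $T + O(xq^{-1-\delta}\log x)$ for
  some $T$ independent of $a$, since averaging over $a$ then identifies $T$.

  Put $M_0 = q^{1/3}$.
  For fixed $v_1$ prime to $q$, an interval of length $y$ contains $y/q + O(1)$
  solutions $v_2$.
  So the pairs with $\min(v_1,v_2) \leq M_0$ contribute a quantity independent
  of $a$, up to an error $O(q^{1/3})$.
  This is acceptable because $x/q \geq q^{3/7}$.

  Let $\rho = q^{-\epsilon/4}$ and $x' = xq^{-\epsilon/2}$.
  Tile $(M_0,\infty)^2$ by the boxes
  \begin{equation*}
    (A, (1+\rho)A] \times (B, (1+\rho)B], \qquad
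    A, B \in \{M_0(1+\rho)^i : i \geq 0\}.
  \end{equation*}
  Theorem~\ref{thm:conic}, with $Q = v_1v_2$, applies to each box with
  $x' \leq AB \leq x$. These boxes have total area $O(x\log x)$.
  Those contained in the region $v_1v_2 \leq x$ therefore contribute a quantity
  independent of $a$, up to $O(xq^{-1-\delta}\log x)$.
  Those that cross the hyperbola have total area $O(\rho x\log x)$, so they
  contain $O(\rho xq^{-1}\log x)$ solutions.

  The boxes with $AB < x'$ lie in the region $v_1v_2 \leq 4x'$.
  They are covered by $O(\log x)$ boxes of the form
  $(A, 2A] \times (0, 4x'/A]$, with $M_0 \leq A \leq 4x'/M_0$.
  By Theorem~\ref{thm:conic}, each of these contains $O(x'/q)$ solutions.
  This completes the proof.
\end{proof}

\end{document}
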